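\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\sv}{\mathsf v}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Diffusion in Gaussian random fields with isotropic increments:\\ the long time limit and the dynamical transition}
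\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Brownian particle moves in a smooth Gaussian potential with isotropic increments on $\R^N$. Its effective diffusivity is defined by sending time to infinity at fixed $N$. We prove that, at every temperature, it converges as $N\to\infty$ to the value predicted by mode-coupling theory. For short range correlated fields the limit is positive exactly above an explicit temperature. Below that temperature the diffusivity is exponentially small in $N$. As a consequence, the Landau--Lifshitz--Matheron formula for log-normal media is false in high dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns transport in the landscape of a locally isotropic Gaussian field. The mean numbers of critical points, local minima and saddles of such landscapes in high dimension are known from \cite{Fy04,AZ20,AZ22}. One of the main reasons for counting them is to learn whether they trap a particle that moves in the landscape. We answer this question for the equilibrium Langevin dynamics, with no restriction on the time scale.

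Let $X_N$ be a centered Gaussian field on $\R^N$ with
\[
\E[(X_N(x)-X_N(y))^2]=ND\Big(\frac{|x-y|^2}N\Big),\qquad D(r)=\int_{(0,\infty)}(1-e^{-r\theta})\,\nu(\dd\theta),
\]
where $\nu\ne0$. We leave out the linear term allowed in $D$, which only adds a constant force. The field is short range correlated (SRC) if $D(\infty)<\infty$, and long range correlated (LRC) otherwise. An SRC field may be taken stationary, with variance $ND(\infty)/2$. Fix an inverse temperature $\beta>0$. Two assumptions are in force everywhere.

\medskip
\textbf{Assumption I} (Smoothness). We have $\int(\theta+\theta^4)\,\nu(\dd\theta)<\infty$.

\medskip
\textbf{Assumption II} (Equilibrium). Up to an additive constant, the potential around the starting point is
\[
V(x)=\beta X_N(x)+\frac{\beta^2N}2D\Big(\frac{|x|^2}N\Big).
\]

The first assumption says that $D$ has four derivatives at $0$, as in \cite{AZ22}. For an SRC field, the second says that the law of $\beta X_N$ is weighted by $e^{-\beta X_N(0)}$. In other words, the starting point is drawn from the Gibbs measure. For every $D$, it makes the force field seen from the particle stationary in time. The particle solves
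\begin{equation}\label{eq:sde}
\dd x_t=-\nabla V(x_t)\,\dd t+\sqrt2\,\dd W_t,\qquad x_0=0.
\end{equation}
Its mean square displacement and its effective diffusivity are
\[
\Delta_N(t)=\frac1N\E|x_t|^2,\qquad \kappa_N(\beta)=\lim_{t\to\infty}\frac{\Delta_N(t)}{2t}.
\]
The limit exists because $\Delta_N$ is concave; see Section \ref{se:2}. For an SRC field, $\kappa_N$ is the usual homogenized coefficient. It describes the diffusion in almost every realization of $\beta X_N$ \cite{KV86,CD16}, and $\kappa_N\,\E e^{-\beta X_N(0)}$ is the effective conductivity of the log-normal medium $e^{-\beta X_N}$.

The prediction for $N=\infty$ \cite{KH93,FM94,CL96} is the mode-coupling equation
\begin{equation}\label{eq:mct}
\Delta'(t)+\beta^2\int_0^tD'(\Delta(s))\,\Delta'(t-s)\,\dd s=2,\qquad \Delta(0)=0.
\end{equation}
We will see that it has a unique nondecreasing solution. Define
\begin{equation}\label{eq:kappa}
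\kappa(\beta)=\Big(1+\beta^2\int_0^\infty D'(\Delta(t))\,\dd t\Big)^{-1},\qquad
\beta_d=\Big(\frac12\sup_{r>0}rD'(r)\Big)^{-1/2},
\end{equation}
with the convention $1/\infty=0$. We begin with bounded times.

\begin{theorem}\label{th:finite}
For every $\beta>0$, we have $\Delta_N'\to\Delta'$ locally uniformly as $N\to\infty$. For every $t$, we have $|x_t|^2/N\to\Delta(t)$ in $L^2$.
\end{theorem}

Our main result says that the limits $t\to\infty$ and $N\to\infty$ commute.

\begin{theorem}\label{th:main}
For every $\beta>0$,
\[
\lim_{N\to\infty}\kappa_N(\beta)=\kappa(\beta).
\]
The limit is positive if and only if the field is SRC and $\beta<\beta_d$. In that case
\[
\lim_{N\to\infty}\ \sup_{t>0}\Big|\frac{\Delta_N(t)}{\Delta(t)}-1\Big|=0.
\]
\end{theorem}

\begin{remark}
No rate of decay of correlations is assumed. The theorem covers the whole interval $(0,\beta_d)$, so it is not a weak disorder result.
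\end{remark}

On the other side of $\beta_d$, the particle is caged for an exponentially long time.

\begin{theorem}\label{th:trap}
Let $\beta>\beta_d$. There are $c,C>0$ such that, for all $N$ and $t$,
\[
\Delta_N(t)\le C(1+te^{-cN}).
\]
If the field is SRC, then $e^{-\beta^2D(\infty)N/2}\le\kappa_N(\beta)\le Ce^{-cN}$.
\end{theorem}

\begin{remark}
For an LRC field with $\beta<\beta_d$, the function $\Delta$ is unbounded and sublinear; see Proposition \ref{pr:mct}. In this regime we prove $\kappa_N\to0$, but we do not determine the growth exponent of $\Delta_N$ at fixed $N$. For weak logarithmic disorder in fixed dimension, see \cite{ABK26}.
\end{remark}

The Landau--Lifshitz--Matheron formula \cite{Ma67} asserts that an isotropic log-normal medium in dimension $N$, whose logarithm has variance $\sigma^2$, has $\kappa_N=e^{-\sigma^2/N}$. It is exact for $N=1,2$. Formal expansions \cite{AI95,DW95} indicate that it fails at order $\sigma^6$ for $N=3$. In our scaling $\sigma^2/N=\beta^2D(\infty)/2$.

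\begin{corollary}\label{co:llm}
For every SRC field and every $\beta>0$, we have $\lim_{N\to\infty}\kappa_N(\beta)<e^{-\beta^2D(\infty)/2}$. Hence the formula fails in all sufficiently high dimensions.
\end{corollary}

Equation \eqref{eq:mct} and its transition come from the physics literature, where the mean-field equations are derived by sending $N\to\infty$ first. For spherical spin glasses, the analogous equations were proved on bounded time intervals in \cite{BDG06}, analyzed at high temperature in \cite{DGM07}, and extended to Gibbs initial conditions in \cite{DS25}. Theorem \ref{th:finite} is the Euclidean counterpart of these results. Like them, it rests on concentration and Gaussian integration by parts. In fixed dimension an SRC field has no transition, and the one predicted by \eqref{eq:mct} has been regarded there as an artifact \cite{DDHL04}. The relation between the two pictures has been studied numerically for the random Lorentz gas \cite{B21}. Quantitative homogenization applies to log-normal and to high contrast media \cite{CGQ24,AKL26}, with constants that depend on the dimension. We know of no earlier rigorous determination of the limit of $\kappa_N$.

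We now describe the difficulty and the method. Concavity and Theorem \ref{th:finite} give $\limsup\kappa_N\le\kappa$. The lower bound involves all time scales, and a Gaussian field has wells of every depth. An exponentially rare well may hold the particle for so long that it dominates the time integral of the force correlation. Our proof has three ingredients.

The first is an exact cavity inequality. The derivative of $V$ in one coordinate is independent of the restriction of $V$ to the orthogonal hyperplane. This bounds the transport in dimension $j$, at every wave vector, by a friction $R_{j-1}$ computed in dimension $j-1$. We turn the bound into a contracting recursion for $R_j$. After order $N$ steps, the recursion forgets an exponentially large initial value.

The second is a cutoff that removes the traps from the friction. It depends only on finitely many local Gaussian variables, so its derivative can be fed into the same recursion. Its construction is inspired by Talagrand's use of the distance to a good set of disorder \cite{Ta03}, and by Subag's observation that nearly orthogonal replicas are insensitive to the disorder \cite{Su24}.

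The third controls returns to short distances. By the Davies--Gaffney estimate, each doubling of the time spent diffusing gains a factor $e^{-cN}$. The depth of the wells within reach at time $t$ grows only like $N\sqrt{\log t}$.

Section \ref{se:2} sets up the notation and proves Theorems \ref{th:finite} and \ref{th:trap}. The cutoff is built in Section \ref{se:3}. Theorem \ref{th:main} and Corollary \ref{co:llm} are proved in Section \ref{se:4}. The Appendix collects standard facts and a weighted Hardy inequality.

\section{Notation and proofs for Theorems \ref{th:finite} and \ref{th:trap}}\label{se:2}

Replacing $D$ by $\beta^2D$, we take $\beta=1$ in all proofs. Put $q=\frac12\sup_rrD'(r)$, which is $\beta^2/\beta_d^2$ in the original units. We identify $\R^j$ with the span of the first $j$ coordinates of $\R^N$. The \emph{diffusion in $\R^j$} is the solution of \eqref{eq:sde} for the restriction of $V$ to $\R^j$. It is well defined, since $V$ is $C^3$ and $\nabla V$ grows at most linearly. We write $\PP^V,\E^V$ for its law given the field, and $r_t=|x_t|^2/N$ in every dimension $j$. For an SRC field we put $\sv=ND(\infty)/2$, and we choose the additive constant so that $V$ is a centered stationary field plus $\frac N2D(|x|^2/N)-\sv$. Then $V(0)$ has mean $-\sv$ and variance $\sv$.

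\subsection{The environment seen from the particle}

Let $\tau_y$ be the shift of the environment by $y$. For a random variable $F$ we write $F(y)=F\circ\tau_y$, and $\partial_lF$ for its derivatives at $y=0$. The weight $e^{V(0)-V(y)}$ has mean one. By the Cameron--Martin formula, it changes the mean of $V$ into $\frac N2D(|\cdot-y|^2/N)$ plus a constant. Hence
\begin{equation}\label{eq:mt}
\E[e^{V(0)-V(y)}F(y)]=\E F .
\end{equation}
What follows applies on any probability space with shifts that carries $V$ and satisfies \eqref{eq:mt}. Differentiating in $y$ gives
\begin{equation}\label{eq:ibp}
\E[\partial_lF]=\E[F\,\partial_lV(0)]
\end{equation}
whenever $F$, $\nabla F$ and $F\nabla V(0)$ are integrable. The diffusion in $\R^j$ is symmetric with respect to $e^{-V}\dd x$. Together with \eqref{eq:mt}, this shows that the environment seen from $x_t$ is stationary. It also gives \emph{time reversal}: the environment and the path $(x_s)_{s\le t}$ have the same joint law as the environment shifted by $x_t$ and the path $(x_{t-s}-x_t)_{s\le t}$.

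On complex $L^2(\PP)$ let $\langle F,f\rangle=\E[\bar Ff]$. For $k\in\R^j$ and the diffusion in $\R^j$, define
\[
P^{j,k}_tf=\E^V[e^{\ii k\cdot x_t}f(x_t)],\qquad \cE_{j,k}(f)=\sum_{l\le j}\E|(\partial_l+\ii k_l)f|^2.
\]
By Lemma \ref{le:form}, $P^{j,k}_t$ is the self-adjoint semigroup of the form $\cE_{j,k}$. We will use the dual norm
\begin{equation}\label{eq:dual}
\|F\|_{j,k}^2=\int_0^\infty\langle F,P_t^{j,k}F\rangle\,\dd t=\sup_f\frac{|\langle F,f\rangle|^2}{\cE_{j,k}(f)}\in[0,\infty].
\end{equation}

Let $b=\partial_1V(0)$. By \eqref{eq:sde} and isotropy,
\begin{equation}\label{eq:rho}
\rho_j(t):=1+\frac1j\E[x_t\cdot\nabla V(0)]=1-\int_0^t\langle b,P_s^{j,0}b\rangle\,\dd s .
\end{equation}
It\^o's formula and time reversal give $\frac{\dd}{\dd t}\E|x_t|^2=2j-2\E[x_t\cdot\nabla V(x_t)]=2j\rho_j(t)$. By \eqref{eq:ibp}, for real $\chi$ we have $\E|e_1+\nabla\chi|^2=1+2\langle b,\chi\rangle+\cE_{j,0}(\chi)$. Therefore
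\begin{equation}\label{eq:var}
\lambda\int_0^\infty e^{-\lambda t}\rho_j(t)\,\dd t=\inf_\chi\E\big[|e_1+\nabla\chi|^2+\lambda\chi^2\big],\qquad\lambda>0,
\end{equation}
where $\nabla$ is the gradient in $\R^j$. Thus $\rho_j$ is nonincreasing with values in $[0,1]$, $\Delta_N$ is concave, and
\begin{equation}\label{eq:kN}
\kappa_N=\lim_{t\to\infty}\rho_N(t)=\inf_\chi\E|e_1+\nabla\chi|^2 .
\end{equation}
Any other unit vector may replace $e_1$. These are the classical formulas of \cite{KV86}.

\subsection{Bounded times}

The case $\alpha=1$ of the next result is Theorem \ref{th:finite}.

\begin{proposition}\label{pr:dmft}
Let $\alpha\in(0,1]$. The system
\begin{equation}\label{eq:alpha}
\rho(t)+\int_0^tD'(\Delta_\alpha(s))\rho(t-s)\,\dd s=1,\qquad\Delta_\alpha(t)=2\alpha\int_0^t\rho(s)\,\dd s
\end{equation}
has a unique nonnegative solution $\rho$. If $j/N\to\alpha$, then $\rho_j\to\rho$ locally uniformly, and $r_t\to\Delta_\alpha(t)$ in $L^2$ for the diffusion in $\R^j$.
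\end{proposition}

\begin{proof}
Let $J_{s,t}$ solve $\partial_tJ_{s,t}=-\nabla^2V(x_t)J_{s,t}$ with $J_{s,s}=I_j$. For $s\le t\le T$ its norm is at most $\bar J=\exp\int_0^T\|\nabla^2V(x_u)\|\dd u$. Jensen's inequality, stationarity and Lemma \ref{le:cov} give
\[
\E\bar J^p\le\E e^{pT\|\nabla^2V(0)\|}\le C_{p,T}.
\]
Stationarity also gives $\E\sup_{t\le T}|x_t|^4\le C_TN^2$.

The derivative of $x_t$ in a direction $h$ of the Cameron--Martin space of $V$ is $-\int_0^tJ_{s,t}\nabla h(x_s)\dd s$, and $|\nabla h|\le\sqrt{D'(0)}\|h\|$. Its derivative in a direction $g$ of the Cameron--Martin space of $W$ is $\sqrt2\int_0^tJ_{s,t}\dot g_s\dd s$. By the Gaussian Poincar\'e inequality,
\begin{equation}\label{eq:conc}
\operatorname{Var}(r_t)\le C_TN^{-2}\,\E[|x_t|^2\bar J^2]\le C_T/N .
\end{equation}

We now compute $\E[x_t\cdot\nabla V(0)]$ in two ways. First apply \eqref{eq:ibp} to the coordinates of $x_t$, with $W$ fixed. This gives $\rho_j(t)=\frac1j\E\tr J_{0,t}$. By stationarity, $\frac1j\E\tr J_{s,t}=\rho_j(t-s)$. Next use Gaussian integration by parts in $\nabla V(0)$. With $\Gamma$ as in Lemma \ref{le:cov},
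\[
\rho_j(t)=1-\frac1j\int_0^t\E\tr[J_{s,t}\Gamma(x_s)]\,\dd s.
\]
The matrix $\Gamma(x_s)-D'(r_s)I_j$ has rank at most one and bounded norm. Using \eqref{eq:conc}, we get
\[
\rho_j(t)+\int_0^tD'(\E r_s)\rho_j(t-s)\,\dd s=1+O(N^{-1/2}),\qquad \E r_t=\frac{2j}N\int_0^t\rho_j(s)\,\dd s.
\]
The function $D'$ is bounded and Lipschitz. By Gronwall's lemma, two $[0,1]$-valued functions that solve \eqref{eq:alpha} up to an error $\varepsilon$ on $[0,T]$ differ there by at most $C_T\varepsilon$. Hence $\rho_j$ converges to a solution. It is unique, since every nonnegative solution is at most $1$. Finally, \eqref{eq:conc} gives the convergence of $r_t$.
\end{proof}

The same Gronwall bound shows that $\Delta(t)$ is continuous in $\beta$. A change of time shows that $\Delta_\alpha(t/\alpha)$ solves \eqref{eq:mct} at inverse temperature $\beta/\sqrt\alpha$.

\begin{proposition}\label{pr:mct}
We have $\Delta'(t)/2\downarrow\kappa$ as $t\to\infty$. Moreover:
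\begin{enumerate}
\item If $\kappa>0$, then the field is SRC, $\kappa\le1-q$ and $\kappa<e^{-D(\infty)/2}$.
\item If $q<1$, then $\Delta$ is unbounded and $\kappa\ge\exp\big(-\frac{D(\infty)}{2(1-q)}\big)$.
\item For an SRC field, $\kappa$ is continuous on $(0,\beta_d)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho=\Delta'/2$ and $m(t)=1+\int_0^tD'(\Delta(s))\dd s$. The function $\rho$ is nonincreasing, as the limit of $\rho_N$. By \eqref{eq:alpha}, $\rho(t)<1=\rho(0)$ for $t>0$. Since $D'$ is also decreasing, \eqref{eq:alpha} gives for $t>0$
\begin{equation}\label{eq:three}
\rho(t)m(t)<1,\qquad \rho(t)+\tfrac12\Delta(t)D'(\Delta(t))\le1,\qquad \rho(t)m(t)\ge1-q .
\end{equation}
For the third inequality, write the equation at time $2t$ and split the integral at $s=t$. The part $s\le t$ and the term $\rho(2t)$ add up to at most $\rho(t)m(t)$. The rest is at most $\frac12\Delta(t)D'(\Delta(t))\le q$.

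If $m(\infty)<\infty$, dominated convergence in \eqref{eq:alpha} gives $\rho(\infty)=1/m(\infty)=\kappa$. Otherwise the first inequality gives $\rho(\infty)=0=\kappa$.

Note that $(\log m)'=D'(\Delta)/m$ and $\frac12(D\circ\Delta)'=D'(\Delta)\rho$. If $\kappa>0$, then $\Delta$ takes all positive values. The first inequality in \eqref{eq:three} then gives $\log m(\infty)>D(\infty)/2$, and the second gives $\kappa+q\le1$. If $q<1$, the third gives $\log m(\infty)\le D(\infty)/(2(1-q))$. It also gives $\rho(t)\ge c/(1+t)$, so $\Delta$ is unbounded. The last assertion follows by dominated convergence in \eqref{eq:kappa}, because $\Delta(t)\ge2\kappa t$ and $\kappa$ is locally bounded below.
\end{proof}

\subsection{Low temperature}

\begin{proof}[Proof of Theorem \ref{th:trap}]
We first take an SRC field. The idea is to find a barrier in the Franz--Parisi potential \cite{FP95}, and to use the barycenter of the enclosed Gibbs measure as a test function.

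Let $f(r)=rD'(r)/2$. It vanishes at $0$ and $\infty$, so it attains its maximum $q>1$. Choose $s_0,c>0$ and $\gamma>1$ with $2f-q\ge1+2c$ on $[s_0,\gamma^2s_0]$. Let $Z(s)$ be the integral of $e^{-V}$ over the shell $s\le|x|^2/N\le\gamma s$. Let $\langle\cdot\rangle_s$ denote the average over independent samples $x,x'$ from the corresponding Gibbs measure. Gaussian integration by parts, followed by symmetrization in $x,x'$, gives
\[
\frac1N\E\langle x\cdot\nabla V(x)\rangle_s=\E\Big\langle2f\Big(\frac{|x|^2}N\Big)-f\Big(\frac{|x-x'|^2}N\Big)\Big\rangle_s\ge1+2c,\qquad s_0\le s\le\gamma s_0 .
\]
By scaling, $s\frac{\dd}{\dd s}\E\log Z(s)=\frac12(N-\E\langle x\cdot\nabla V(x)\rangle_s)\le-cN$ on this interval. Put $\mathcal X=Z(\gamma s_0)/Z(s_0)$. Then $\log\mathcal X$ has mean at most $-cN\log\gamma$, and it is $2\sqrt{\sv}$-Lipschitz in the Cameron--Martin norm. For a large fixed $p$,
\[
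\E\mathcal X^{2/p}\le\exp\Big(-\frac{2cN\log\gamma}p+\frac{8\sv}{p^2}\Big)\le e^{-c'N}.
\]

Let $w(x)=w_0(|x|^2/N)^p$, where $w_0$ is smooth with values in $[0,1]$, equals $1$ on $[0,\gamma s_0]$, and vanishes beyond $\gamma^2s_0$. Define the random vector
\[
\chi=\frac{\int x\,w(x)e^{-V(x)}\dd x}{\int w(x)e^{-V(x)}\dd x}.
\]
Then $|\chi|\le C\sqrt N$, and $y+\chi(y)$ is the barycenter of $w(x-y)e^{-V(x)}\dd x$. Moreover $|\nabla w|\le CN^{-1/2}w^{1-1/p}$, and $\nabla w$ is supported in the shell that defines $Z(\gamma s_0)$. By H\"older's inequality,
\[
\|I_N+\nabla\chi\|_{\rm HS}\le C\sqrt N\,\frac{\int|\nabla w|e^{-V}}{\int we^{-V}}\le C\mathcal X^{1/p}.
\]
Use the $l$th coordinate of $\chi$ in \eqref{eq:var} with direction $e_l$, and average over $l$. The left side of \eqref{eq:var} is then at most $C(e^{-c'N}+\lambda)$. It is also at least $\lambda\Delta_N(1/\lambda)/(2e)$. This proves the bound on $\Delta_N$, and hence the upper bound on $\kappa_N$.

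For an LRC field, restrict $\nu$ to $[\theta_0,\infty)$, with $\theta_0$ so small that we still have $q>1$. This writes $V$ as a sum of two independent potentials, the first of which is SRC. The function $\chi$ built from the first is admissible in \eqref{eq:var} and gives the same bound.

Finally, for an SRC field, \eqref{eq:ibp} gives $\E[e^{V(0)}\partial_1\chi]=0$ for every $\chi$. By \eqref{eq:kN} and the Cauchy--Schwarz inequality, $\kappa_N\ge(\E e^{V(0)})^2/\E e^{2V(0)}=e^{-\sv}$.
\end{proof}

\section{A local cutoff for the traps}\label{se:3}

In this section the field is SRC and $q<1$. Fix $\delta\in(0,1/2)$ such that $\alpha=1-\delta>q$, and put $n=\lfloor\alpha N\rfloor$. By Propositions \ref{pr:dmft} and \ref{pr:mct} and the change of time above, there is $c_0>0$ with
\begin{equation}\label{eq:R}
c_0\le\Delta_\alpha'\le2,\qquad R^2:=\int_0^\infty D'(\Delta_\alpha(t))\,\dd t=\frac1{\kappa(\beta/\sqrt\alpha)}-1<\infty .
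\end{equation}
From now on constants may depend on $D$ and $\delta$. The cutoff will be defined from the field on $\R^n$. The other $N-n$ coordinates are reserved for the recursion.

\subsection{Local Gaussian variables}

Let $\gamma_N$ be the standard Gaussian measure on $\R^N$. Let $\cH$ be the real Hilbert space of complex functions $u\in L^2(\nu\otimes\gamma_N)$ with $u(\theta,-z)=\overline{u(\theta,z)}$. Define
\[
U_yu=e^{\ii\sqrt{2\theta/N}\,z\cdot y}u,\qquad\Phi(x)=\sqrt{N/2}\;U_x1 .
\]
Then $\langle\Phi(x),\Phi(y)\rangle=\sv-\frac N2D(|x-y|^2/N)$. Let $\xi$ be the Gaussian process on $\cH$ with covariance $\langle u,u'\rangle$ and mean $-\langle u,\Phi(0)\rangle$. We take $V(x)=\xi(\Phi(x))$ and $\tau_y\xi=\xi\circ U_y$. The identity \eqref{eq:mt} holds for all functions of $\xi$. Shifting $\xi$ by $h\in\cH$ adds to $V$ the function $h(x)=\langle h,\Phi(x)\rangle$.

Let $\cH_j$ consist of the functions of $\theta,z_1,\dots,z_j$ only. Let $\mathcal F_j$ be the $\sigma$-field generated by $\xi$ on $\cH_j$. It determines $V$ on $\R^j$. For $u\in\cH_j$ with $\sqrt\theta\,u\in\cH_j$ we have
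\[
\partial_{j+1}[\xi(u)]=\xi(\ii\sqrt{2\theta/N}\,z_{j+1}u).
\]
The argument on the right is orthogonal to $\cH_j$. So these derivatives are centered and independent of $\mathcal F_j$, and for $y\in\R^j$,
\begin{equation}\label{eq:cav}
\E\big[\partial_{j+1}[\xi(u)]\cdot\partial_{j+1}[\xi(u')](y)\big]=\frac2N\langle u,\theta U_yu'\rangle .
\end{equation}
For $u=u'=\Phi(0)$ the right side equals $D'(|y|^2/N)$.

\begin{lemma}\label{le:proj}
Given $\varepsilon,r_*>0$, there are $c,C>0$ and, for each large $N$, a finite rank orthogonal projection $\Pi$ in $\cH_n$ with the following properties.
\begin{enumerate}
\item If $h\in\cH_n$ and $\Pi h=0$, then $|\nabla h(x)|\le\varepsilon\|h\|$ for $x\in\R^n$ with $|x|^2\le r_*N$.
\item If $u,u'$ are in the range of $\Pi$, then $|\langle u,\theta U_yu'\rangle|\le Ce^{-c|y|^2/N}\|u\|\|u'\|$ for all $y\in\R^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
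Let $\mathcal U$ be a finite dimensional space of real functions in $L^2(\nu)$, all supported in a compact subset of $(0,\infty)$. Let $\Pi$ project onto the elements of $\cH_n$ that are polynomials of degree at most $p$ in $z$, with coefficients in $\mathcal U+\ii\,\mathcal U$. This projection commutes with rotations of $\R^n$. For a unit vector $e\in\R^n$,
\[
e\cdot\nabla h(x)=\big\langle h,\ \ii\sqrt\theta\,(z\cdot e)e^{\ii\sqrt{2\theta/N}z\cdot x}\big\rangle .
\]
After a rotation, $e,x\in\R^2$. The functions on the right then form a compact subset of $\cH_2$ that does not depend on $N$. So the first property holds for a choice of $\mathcal U$ and $p$ that does not depend on $N$.

For the second property, fix $\theta$, rotate $y$ to the first axis, and expand in the Hermite polynomials $H_0,\dots,H_p$ of $z_1$. Each entry $\int H_lH_{l'}e^{\ii az_1}\dd\gamma_1$ is a polynomial in $a$ times $e^{-a^2/2}$. Here $a^2=2\theta|y|^2/N$, and $\theta$ stays in a compact subset of $(0,\infty)$.
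\end{proof}

\subsection{The cost of escaping}

Let $T=2^I$ with $I\in\mathbb N$. Let $\cA$ be the set of paths in $\R^n$, started at $0$, such that
\[
\sup_{t\le T}|x_t|\le N,\qquad\Big||x_{2^l}|-\sqrt{N\Delta_\alpha(2^l)}\Big|\le\sqrt N\quad(1\le l\le I).
\]
Put $a=\PP^V(\cA)$ for the diffusion in $\R^n$. By Proposition \ref{pr:dmft} and the moment bound in its proof, $a\to1$ in probability as $N\to\infty$. The next result dominates $1/a$ by a local variable. It is essential that $\Lambda$ and $\Pi$ do not depend on $T$.

\begin{proposition}\label{pr:cut}
There are a constant $\Lambda$ and a choice of $\varepsilon,r_*$ in Lemma \ref{le:proj} such that the following holds for every $T$. For all large $N$ there is a nonnegative $\Lambda$-Lipschitz function $Y$ of $\Pi\xi$ with
\[
\E\big[(e^{-2Y^2}/a)^4\big]\le2,\qquad\lim_{N\to\infty}\E Y^4=0 .
\]
\end{proposition}

\begin{proof}
Choose $t_0$ with $\int_{t_0}^\infty2D'(c_0t)\dd t\le1/64$. Put $r_*=2t_0+1$, $\varepsilon^2=1/(64t_0)$ and $\Lambda^2=t_0D'(0)+1$. Let $\mathcal Q$ be the set of laws $Q$ on paths such that $Q(\cA)=1$ and, for all $h\in\cH_n$,
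\begin{equation}\label{eq:Q}
\E_Q\int_0^T|\nabla h(x_t)|^2\dd t\le\begin{cases}4\Lambda^2\|h\|^2&\text{always},\\ \|h\|^2/16&\text{if }\Pi h=0 .\end{cases}
\end{equation}
The set $\mathcal Q$ is deterministic.

We claim that $\PP^V(\cdot\mid\cA)\in\mathcal Q$ with probability tending to one. Let $\mu_t$ be the law of $x_t$ under $\PP^V$. The map $h\mapsto\nabla h$ from $\cH_n$ to $L^2(\mu_t;\R^n)$, composed with its adjoint, is the integral operator with kernel $\Gamma(x-y)$. By Lemma \ref{le:cov} and the Hilbert--Schmidt bound,
\[
\E^V|\nabla h(x_t)|^2\le2\|h\|^2\Big(\iint D'\Big(\frac{|x-y|^2}{2N}\Big)^2\mu_t(\dd x)\mu_t(\dd y)\Big)^{1/2}.
\]
Take two independent copies of $x_t$ in the same field. By time reversal and the Markov property, their difference has the annealed law of $x_{2t}$. So the double integral converges in $L^1$ to $D'(\Delta_\alpha(2t)/2)^2\le D'(c_0t)^2$. Times $t\in[t_0,T]$ therefore contribute at most $(1/64+o(1))\|h\|^2$ to $\E^V\int_0^T|\nabla h(x_t)|^2\dd t$. Here $o(1)$ is independent of $h$ and tends to zero in probability.

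Times $t\le t_0$ contribute at most $t_0D'(0)\|h\|^2$. If $\Pi h=0$, they contribute at most
\[
\Big(\varepsilon^2t_0+D'(0)\int_0^{t_0\wedge T}\PP^V(r_t>r_*)\,\dd t\Big)\|h\|^2=(1/64+o(1))\|h\|^2.
\]
Conditioning on $\cA$ multiplies these bounds by at most $1/a=1+o(1)$. The claim follows.

Now let $\mathrm H$ denote relative entropy, and define
\[
d=\inf_{Q\in\mathcal Q}\mathrm H(Q\mid\PP^V)^{1/2}.
\]
By Lemma \ref{le:ent}, $2\,\mathrm H(Q\mid\PP^V)^{1/2}$ is the norm of $\eta_t+\nabla V(x_t)$ in $L^2(Q\otimes\dd t)$, where $\eta$ depends only on $Q$. Paths in $\cA$ stay in a fixed ball. So, for large $N$, $d$ is a finite and continuous function of $V\in C^1(\R^n)$. By \eqref{eq:Q} and the triangle inequality, $d$ is $\Lambda$-Lipschitz along $\cH_n$ and $\frac18$-Lipschitz along the kernel of $\Pi$.

Since $Q(\cA)=1$ on $\mathcal Q$, we have $d^2\ge-\log a$. Equality holds when $\PP^V(\cdot\mid\cA)\in\mathcal Q$. Hence $d\to0$ in probability, and Gaussian concentration gives $\E d^4\to0$.

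Let $Y=\E[d\mid\Pi\xi]$. It is $\Lambda$-Lipschitz and $\E Y^4\to0$. Given $\Pi\xi$, the variable $d-Y$ is centered and sub-Gaussian with variance parameter $1/64$. Thus $\E e^{8(d-Y)^2}\le(1-16/64)^{-1/2}\le2$. To finish, note that $1/a\le e^{d^2}\le e^{2Y^2+2(d-Y)^2}$.
\end{proof}

Put $K=D(\infty)/2+2$. The cutoff $\psi$ and its companions are
\[
\psi_0=\frac1{1+e^{-V(0)-\sv-N}},\qquad\psi=\psi_0e^{-2Y^2},\qquad\psi_1=\frac Y{\sqrt N}\,\psi,\qquad\psi_2=\psi_1\one\{Y^2\le KN\}.
\]
They are $\mathcal F_n$-measurable with values in $[0,1]$, and $\psi\to1$ in probability. Since $Ye^{-Y^2}\le1$ and $\psi_0\le e^{(K-1)N}e^{V(0)}$,
\begin{equation}\label{eq:psi}
\psi,\psi_1\le e^{(K-1)N}e^{V(0)},\qquad\psi_2\le\sqrt K\,\psi,\qquad0\le\psi_1-\psi_2\le e^{-N}e^{V(0)}.
\end{equation}

\section{The effective diffusivity}\label{se:4}

Until the proof of Theorem \ref{th:main} we keep the setting of Section \ref{se:3}. The index $j$ ranges over
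\begin{equation}\label{eq:range}
n+\delta N/2\le j\le N-1 .
\end{equation}
Every $o(1)$ refers to $N\to\infty$ with $T$ fixed, and is uniform in $j$.

Call $\phi$ a \emph{kernel} if $\phi(r)=\int e^{-r\theta}\mu(\dd\theta)$ for a finite positive measure $\mu$ on $(0,\infty)$ such that
\[
\|\phi\|_1=\int_0^\infty\phi(r)\,\dd r=\int\theta^{-1}\mu(\dd\theta)<\infty.
\]
For example, $D'$ is a kernel. Let $\sigma_\phi$ be the mixture under $\mu$ of the Gaussian laws on $\R^j$ with mean zero and covariance $2\theta I_j/N$. Its Fourier transform is $\phi(|x|^2/N)$. For a random variable $w\ge0$ and the diffusion in $\R^j$, define
\begin{equation}\label{eq:N}
\cN_j(w,\phi)^2=\int_0^\infty\E[w\,w(x_t)\,\phi(r_t)]\,\dd t=\int\|w\|_{j,k}^2\,\sigma_\phi(\dd k).
\end{equation}
The first expression shows that $\cN_j$ is monotone in $w$. The second shows that it is subadditive in $w$.

\subsection{Removing one coordinate}

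Let $\phi_1(r)=32\Lambda^2Ce^{-cr}$, where $c,C$ come from Lemma \ref{le:proj}. This kernel does not depend on $T$. Define the friction
\[
R_j=\cN_j(\psi,D')+\cN_j(\psi_1,\phi_1).
\]

\begin{lemma}\label{le:cav}
We have $\kappa_N\ge(\E\psi)^2/(1+R_{N-1}^2)$. For large $N$ and every kernel $\phi$,
\[
\cN_j(\psi,\phi)^2\le\frac2\delta\|\phi\|_1(1+R_{j-1}^2),\qquad\cN_j(e^{V(0)},\phi)^2\le\frac2\delta\|\phi\|_1 .
\]
\end{lemma}

\begin{proof}
Let $n<m\le N$. A flow of intensity $\psi$ in direction $e_m$ leaves the source
\[
\zeta=\psi\,\partial_mV(0)-\partial_m\psi=\psi\psi_0\,\partial_mV(0)+4\psi Y\,\partial_mY=:\zeta'+\zeta''.
\]
By \eqref{eq:ibp}, $\E[\psi\,\partial_mf]=\E[\zeta f]$. The chain rule gives $\partial_mY=\partial_m[\xi(u)]$, where $u$ is frozen at the gradient of $Y$. This gradient is $\mathcal F_n$-measurable, lies in the range of $\Pi$, and has norm at most $\Lambda$. By \eqref{eq:cav} and Lemma \ref{le:proj}, for $y\in\R^{m-1}$ and $r=|y|^2/N$,
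\[
\big|\E[\zeta'\zeta'(y)\mid\mathcal F_{m-1}]\big|\le\psi\,\psi(y)D'(r),\qquad
\big|\E[\zeta''\zeta''(y)\mid\mathcal F_{m-1}]\big|\le\psi_1\psi_1(y)\phi_1(r).
\]
The diffusion in $\R^{m-1}$ depends only on $\mathcal F_{m-1}$ and $W$. So we may put $y=x_t$ and integrate in $t$. By \eqref{eq:dual},
\begin{equation}\label{eq:src}
\|\zeta\|_{m-1,k}\le R_{m-1}\qquad\text{for all }k\in\R^{m-1}.
\end{equation}

Take $m=N$. For every $\chi$,
\[
\E\psi=\E[\psi(1+\partial_N\chi)]-\E[\zeta\chi]\le\big(\E(1+\partial_N\chi)^2\big)^{1/2}+R_{N-1}\cE_{N-1,0}(\chi)^{1/2}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:kN} give the first assertion.

Now take $m=j$ and $k\in\R^j$. For every $f$,
\[
\ii k_j\E[\psi f]=\E[\psi(\partial_j+\ii k_j)f]-\E[\zeta f].
\]
In the same way, \eqref{eq:src} gives $\|\psi\|_{j,k}^2\le(1+R_{j-1}^2)/k_j^2$. Rotations of the coordinates $n+1,\dots,j$ preserve the law of $\xi$ and fix $\psi$. So we may replace $k_j^2$ by $|k_\perp|^2$, where $k_\perp=(k_{n+1},\dots,k_j)$. By \eqref{eq:range},
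\[
\int\frac{\sigma_\phi(\dd k)}{|k_\perp|^2}=\frac{N\|\phi\|_1}{2(j-n-2)}\le\frac2\delta\|\phi\|_1 .
\]
This proves the bound for $\psi$. The same argument applies to $e^{V(0)}$, whose source is zero and whose second moment is one.
\end{proof}

Together with \eqref{eq:psi}, the last bound gives for large $N$
\begin{equation}\label{eq:crude}
R_j\le e^{KN},\qquad\cN_j(\psi_1-\psi_2,\phi_1)=o(1).
\end{equation}

\subsection{Moving the source along escaping paths}

From $z\in\R^j$ we may run the diffusion in the slice $z+\R^n$. We call it the \emph{slice diffusion}. It is symmetric with respect to $e^{-V}\dd z$ on $\R^j$. For $w\in\{\psi,\psi_2\}$ define, using the slice diffusion,
\[
M_w(z,\dd y)=\E_z^V\Big[\frac wa(x_T)\,\one\{(x_{T-s}-x_T)_{s\le T}\in\cA\};\ x_T\in\dd y\Big],\qquad
\tilde w_k=\int e^{\ii k\cdot y}M_w(0,\dd y).
\]
Thus $\tilde w_k$ is the result of carrying the source $w$ along the slice diffusion conditioned on $\cA$. It belongs to $L^2$ by Proposition \ref{pr:cut}. Let $G$ be the Green kernel of the diffusion in $\R^j$. For any measurable $\phi\ge0$ put
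\begin{equation}\label{eq:tN}
\tN_j(w,\phi)^2=\E\iiint M_w(0,\dd y)\,G(0,\dd z)\,M_w(z,\dd y')\,\phi\Big(\frac{|y-y'|^2}N\Big).
\end{equation}
This is monotone in $w$ and $\phi$, and additive in $\phi$. If $\phi$ is a kernel, it equals $\int\|\tilde w_k\|_{j,k}^2\,\sigma_\phi(\dd k)$.

\begin{lemma}\label{le:move}
For every kernel $\phi$,
\[
|\cN_j(\psi,\phi)-\tN_j(\psi,\phi)|\le\Big(\int_0^\infty\phi(\Delta_\alpha(t))\,\dd t\Big)^{1/2}+o(1),\qquad
|\cN_j(\psi_2,\phi)-\tN_j(\psi_2,\phi)|=o(1).
\]
\end{lemma}

\begin{proof}
Both $\cN_j(\psi,\phi)$ and $\cN_j(\psi_2,\phi)$ are finite by \eqref{eq:psi} and Lemma \ref{le:cav}. So it suffices to bound $\|w-\tilde w_k\|_{j,k}$ in $L^2(\sigma_\phi)$. In this proof $x$ is the diffusion in $\R^n$, and $P_t=P_t^{n,(k_1,\dots,k_n)}$. Let $Z=w\one_\cA/a$, so that $\E^VZ=w$. By time reversal,
\[
\langle w-\tilde w_k,f\rangle=\E\big[Z\big(f-e^{\ii k\cdot x_T}f(x_T)\big)\big].
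\]
We also have
\begin{equation}\label{eq:incr}
\E\big|f-e^{\ii k\cdot x_T}f(x_T)\big|^2=2\langle f,(1-P_T)f\rangle\le2T\cE_{j,k}(f).
\end{equation}
For $w=\psi_2$, Proposition \ref{pr:cut} gives $\E Z^2\le N^{-1}(2\E Y^4)^{1/2}\to0$. This proves the second assertion, since $\sigma_\phi$ has finite mass $\phi(0)$.

For $w=\psi$, we have $Z\to1$ in probability and $\E Z^4\le2$, so $Z\to1$ in $L^2$. By \eqref{eq:incr},
\[
\|\psi-\tilde\psi_k\|_{j,k}\le\|(1-P_T)1\|_{j,k}+o(1)
\]
uniformly in $k$. Enlarging the form decreases the dual norm, so we may compute the norm on the right in dimension $n$. The spectral theorem and the bound $(1-e^{-T\lambda})^2/\lambda\le\int_0^Te^{-t\lambda}\dd t$ show that its square is at most $\int_0^T\langle1,P_t1\rangle\dd t$. Integrating against $\sigma_\phi$ gives $\int_0^T\E\phi(r_t)\dd t$. By Proposition \ref{pr:dmft}, this converges to $\int_0^T\phi(\Delta_\alpha(t))\dd t$.
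\end{proof}

After the move, nearby sources no longer interact. This is the only place where $T$ has to be large.

\begin{lemma}\label{le:near}
For every $L>0$ there is $T=2^I$ such that $\tN_j(\psi,\one_{[0,L]})=o(1)$.
\end{lemma}

\begin{proof}
Let $\ell=\sqrt{LN}$, and let $B_s$ be the centered ball of radius $s$ in $\R^j$. Write $(\cdot,\cdot)_V$ and $\|\cdot\|_V$ for the inner product and norm of $L^2(\R^j,e^{-V}\dd z)$. We have
\[
\one\{|y-y'|\le\ell\}\le\frac1{|B_\ell|}\int\one_{o+B_{2\ell}}(y)\,\one_{o+B_{2\ell}}(y')\,\dd o .
\]
Insert this in \eqref{eq:tN}, and use \eqref{eq:mt} to move $o$ to the origin. With $u(z)=M_\psi(z,B_{2\ell})$, we obtain
\[
\tN_j(\psi,\one_{[0,L]})^2\le\frac1{|B_\ell|}\E\big[e^{V(0)}(u,Gu)_V\big].
\]
The function $u$ is supported in $B_{s\sqrt N}$, where $s=2\sqrt L+\sqrt{2T}+1$. Lemma \ref{le:hardy} gives $(u,Gu)_V\le\Theta\|u\|_V^2$. For large $N$ it also gives $(\E\Theta^4)^{1/4}\le e^{C_LN\sqrt I}$, where $C_L$ does not depend on $I$.

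We next bound $\|u\|_V$. A path that starts in $B_{2\ell}$ and has increments in $\cA$ lies at time $2^l$ in the shell
\[
A_l=\Big\{z:\ \Big||z|-\sqrt{N\Delta_\alpha(2^l)}\Big|\le\sqrt N+2\ell\Big\}.
\]
By \eqref{eq:R}, $\sqrt{\Delta_\alpha(2t)}-\sqrt{\Delta_\alpha(t)}\ge c_0\sqrt t/4$. So there is $l_0=l_0(L)$ such that $A_l$ and $A_{l+1}$ are at distance at least $c_0\sqrt{2^lN}/8$ for $l\ge l_0$. Let $S_t$ be the semigroup of the slice diffusion. Lemma \ref{le:dg}, applied in each slice, gives
\[
\|\one_{A_{l+1}}S_{2^l}\one_{A_l}\|\le e^{-c_1N},\qquad c_1=c_0^2/256,\quad l\ge l_0.
\]
By the definition of $M_\psi$ and the Markov property,
\[
0\le u\le\one_{A_I}S_{2^{I-1}}\one_{A_{I-1}}\cdots\one_{A_{l_0+1}}S_{2^{l_0}}\one_{A_{l_0}}S_{2^{l_0}}\Big[\frac\psi a\one_{B_{2\ell}}\Big].
\]
Therefore
\[
\tN_j(\psi,\one_{[0,L]})^2\le\frac{e^{-2c_1(I-l_0)N}}{|B_\ell|}\int_{B_{2\ell}}\E\Big[e^{V(0)-V(y)}\,\Theta\,\frac{\psi(y)^2}{a(y)^2}\Big]\dd y .
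\]
Apply the Cauchy--Schwarz inequality under the weight $e^{V(0)-V(y)}$. By \eqref{eq:mt} and Proposition \ref{pr:cut}, the weighted mean of $(\psi(y)/a(y))^4$ is at most $2$. The weighted mean of $\Theta^2$ is at most $e^{\sv}(\E\Theta^4)^{1/2}$, because $\E e^{2V(0)-2V(y)}\le e^{2\sv}$. Since $|B_{2\ell}|\le2^N|B_\ell|$, the right side is at most
\[
\sqrt2\,\exp\Big(N\Big[\log2+\frac{D(\infty)}4+C_L\sqrt I-2c_1(I-l_0)\Big]\Big).
\]
The bracket is negative when $I$ is large.
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{pr:low}
We have $\liminf_{N\to\infty}\kappa_N\ge\kappa(\beta/\sqrt\alpha)$.
\end{proposition}

\begin{proof}
Let $\phi_*=D'+K\phi_1$ and $\phi_L(r)=\phi_*((r+L)/2)$. Both are kernels, neither depends on $T$, and
\[
\phi_*\le\phi_*(0)\one_{[0,L]}+\phi_L,\qquad\|\phi_L\|_1=2\int_{L/2}^\infty\phi_*(r)\,\dd r .
\]
Put $\omega=2\|\phi_L\|_1^{1/2}\big(c_0^{-1/2}+(2/\delta)^{1/2}\big)$, which tends to zero as $L\to\infty$. Fix $L$ so large that $\omega^{\delta/3}e^K<1$. Then fix $T$ as in Lemma \ref{le:near}. For $j$ in the range \eqref{eq:range},
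\begin{align*}
R_j&\le\cN_j(\psi,D')+\cN_j(\psi_2,\phi_1)+o(1)&&\text{by \eqref{eq:crude}}\\
&\le R+\tN_j(\psi,D')+\tN_j(\psi_2,\phi_1)+o(1)&&\text{by Lemma \ref{le:move} and \eqref{eq:R}}\\
&\le R+2\tN_j(\psi,\phi_*)+o(1)&&\text{by \eqref{eq:psi}}\\
&\le R+2\tN_j(\psi,\phi_L)+o(1)&&\text{by Lemma \ref{le:near}}\\
&\le R+2(\|\phi_L\|_1/c_0)^{1/2}+2\cN_j(\psi,\phi_L)+o(1)&&\text{by Lemma \ref{le:move} and \eqref{eq:R}}\\
&\le R+\omega(1+R_{j-1})+o(1)&&\text{by Lemma \ref{le:cav}.}
\end{align*}
At the smallest $j$ in \eqref{eq:range} we have $R_j\le e^{KN}$ by \eqref{eq:crude}. At least $\delta N/3$ further steps lead to $j=N-1$. Hence
\[
R_{N-1}\le\frac{R+\omega+o(1)}{1-\omega}+\omega^{\delta N/3}e^{KN}=\frac{R+\omega}{1-\omega}+o(1).
\]
Since $\E\psi\to1$, Lemma \ref{le:cav} gives
\[
\liminf_{N\to\infty}\kappa_N\ge\Big[1+\Big(\frac{R+\omega}{1-\omega}\Big)^2\Big]^{-1}.
\]
Send $L\to\infty$ and use \eqref{eq:R}.
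\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{co:llm}]
For every $t$ we have $\kappa_N\le\rho_N(t)$, and $\rho_N(t)\to\Delta'(t)/2$. Letting $t\to\infty$ gives $\limsup\kappa_N\le\kappa$. By Proposition \ref{pr:mct}, $\kappa>0$ exactly when the field is SRC and $\beta<\beta_d$. In all other cases the limit of $\kappa_N$ is therefore zero, as claimed.

Suppose that $\kappa>0$. Send $\delta\to0$ in Proposition \ref{pr:low} and use the continuity of $\kappa$. This gives $\kappa_N\to\kappa$. The functions $\Delta_N'$ are nonincreasing and converge locally uniformly to $\Delta'$. We now know that their limits at infinity also converge. So they converge uniformly on $[0,\infty)$. Since $\Delta(t)\ge2\kappa t$, the ratio $\Delta_N/\Delta$ converges uniformly to one.

The corollary is immediate if $\kappa=0$. Otherwise it follows from item 1 of Proposition \ref{pr:mct}.
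\end{proof}

\begin{example}
The three functions
\[
D(r)=1-e^{-r},\qquad D(r)=\log(1+r),\qquad D(r)=\sqrt{1+2r}-1
\]
all have $D'(0)=1$ and $D''(0)=-1$. The mean density of critical points of any given index depends only on these two numbers \cite{AZ22}, so it is the same for the three fields. Their dynamics differ. The first field has $\beta_d=\sqrt{2e}$, and its limiting diffusivity is positive for all $\beta<\beta_d$. The second has $\beta_d=\sqrt2$, and for $\beta<\beta_d$ the limiting motion is unbounded but subdiffusive. The third has $\beta_d=0$, so the particle is caged for an exponentially long time at every temperature. Thus the complexity without a constraint on the critical value does not determine whether the landscape traps the particle.
\end{example}

\appendix
\section{Covariances and analytic estimates}

We keep the normalization $\beta=1$. The covariances below follow by differentiating the covariance of $X_N$. The law of the Hessian is given in \cite[Section 2]{AZ22}.

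\begin{lemma}\label{le:cov}
Let $r=|x|^2/N$. Then $\operatorname{Cov}(\partial_lV(0),V(x)-V(0))=D'(r)x_l$, and
\[
\Gamma(x):=\operatorname{Cov}(\nabla V(y+x),\nabla V(y))=D'(r)I+2D''(r)\frac{xx^{\mathsf T}}N,\qquad\|\Gamma(x)\|\le2D'(r/2).
\]
The Hessian $\nabla^2V(0)$ has the law of $\sqrt{-4D''(0)}\,\mathrm{GOE}_N+(D'(0)+\sqrt{-2D''(0)/N}\,g)I_N$. Here $g$ is an independent standard Gaussian variable, and $\mathrm{GOE}_N$ has limiting spectrum $[-\sqrt2,\sqrt2]$. In particular $\sup_N\E e^{p\|\nabla^2V(0)\|}<\infty$ for every $p$.
\end{lemma}

\begin{lemma}\label{le:form}
The semigroup $P_t^{j,k}$ is associated with the closed form $\cE_{j,k}$. The domain of the form consists of all $f\in L^2(\PP)$ whose weak derivatives $\partial_1f,\dots,\partial_jf$ are in $L^2(\PP)$.
\end{lemma}

\begin{proof}
Let $F$ be bounded and $\lambda>0$. Let $f$ be the resolvent at $\lambda$ applied to $F$, taken either for the form or for the semigroup. In both cases $u(y)=e^{\ii k\cdot y}f(y)$ is a weak solution on $\R^j$ of
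\[
\lambda u-e^V\operatorname{div}(e^{-V}\nabla u)=e^{\ii k\cdot y}F(y).
\]
By \eqref{eq:mt}, $\int|u|^2e^{-V-\varepsilon|y|}\dd y<\infty$ almost surely for every $\varepsilon>0$. The difference $u_0$ of the two solutions satisfies the Caccioppoli inequality $\lambda\int|u_0|^2\eta^2e^{-V}\le\int|u_0|^2|\nabla\eta|^2e^{-V}$ for compactly supported Lipschitz $\eta$. Let $\eta$ approach $e^{-\varepsilon|y|/2}$ with $\varepsilon^2<4\lambda$. This gives $u_0=0$.
\end{proof}

\begin{lemma}[Davies--Gaffney, \cite{Da92,Gr09}]\label{le:dg}
Let $S_t$ be the semigroup on $L^2(\R^n,e^{-V}\dd x)$ associated with the form $\int|\nabla f|^2e^{-V}\dd x$. For measurable sets $A,A'$ we have $\|\one_{A'}S_t\one_A\|\le\exp(-\operatorname{dist}(A,A')^2/(4t))$.
\end{lemma}

\begin{lemma}[Girsanov--F\"ollmer, \cite{Fo85}]\label{le:ent}
Let $Q$ be a law on paths on $[0,T]$ that start at $0$ and stay in a fixed ball. Then $\mathrm H(Q\mid\PP^V)$ is finite either for all $V\in C^2$ or for none. If it is finite, the canonical process has an adapted drift $\eta_t$ under $Q$, and
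\[
\mathrm H(Q\mid\PP^V)=\frac14\E_Q\int_0^T|\eta_t+\nabla V(x_t)|^2\,\dd t .
\]
\end{lemma}

\begin{lemma}\label{le:hardy}
Let the field be SRC. Let $s\ge1$, $N\ge12$ and $N/2\le j\le N$, and let $G$ be the Green kernel of the diffusion in $\R^j$. There is a random variable $\Theta$ such that $(u,Gu)_V\le\Theta\|u\|_V^2$ for all $u$ supported in $B_{s\sqrt N}$, and
\[
(\E\Theta^4)^{1/4}\le s^2N\exp\big(CN\sqrt{\log(2+s)}\big),
\]
where $C$ depends only on $D$.
\end{lemma}

\begin{proof}
Put $\ell=s\sqrt N$ and $\Xi=\sup_{x\in\R^j}\big(|V(x)|-(j-3)\log_+(|x|/\ell)\big)$. Let $f$ be smooth with compact support, let $e$ be a unit vector, and let $\varrho\le\ell$. For $t\ge\varrho$ we have $e^{V(te)}\le e^\Xi(t/\varrho)^{j-3}$. Hence
\begin{align*}
f(\varrho e)^2&\le\int_\varrho^\infty e^{V(te)}t^{1-j}\dd t\int_0^\infty|\nabla f(te)|^2e^{-V(te)}t^{j-1}\dd t\\
&\le e^\Xi\varrho^{2-j}\int_0^\infty|\nabla f(te)|^2e^{-V(te)}t^{j-1}\dd t .
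\end{align*}
Multiply by $e^{-V(\varrho e)}\varrho^{j-1}\le e^\Xi\varrho^{j-1}$ and integrate over $\varrho\le\ell$ and $e$. With $\Theta=\ell^2e^{2\Xi}$ we get $\|f\one_{B_\ell}\|_V^2\le\Theta\|\nabla f\|_V^2$. Since $(u,Gu)_V=\sup_f(u,f)_V^2/\|\nabla f\|_V^2$, the first assertion follows.

The variance of $V(x)$ and the absolute value of its mean are at most $\sv$. The standard deviation of $V(x)-V(y)$ is at most $\sqrt{D'(0)}|x-y|$. Dudley's bound and Gaussian concentration give
\[
\E\exp\Big(8\sup_{|x|\le t\sqrt N}|V(x)|\Big)\le\exp\big(CN\sqrt{\log(2+t)}\big).
\]
Splitting $\R^j$ into dyadic shells and using $j-3\ge N/4$, we find
\[
\E e^{8\Xi}\le\sum_{l\ge0}2^{-2Nl}\exp\big(CN\sqrt{\log(2+2^{l+1}s)}\big)\le\exp\big(C'N\sqrt{\log(2+s)}\big).\qedhere
\]
\end{proof}

\end{document}
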